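\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amsthm,amsfonts,amssymb}

\def\RR{{\mathbb R}}
\def\CC{{\mathbb C}}
\def\diff{{{\rm Diff}^+(S^1)}}
\def\A{{\mathcal A}}
\def\B{{\mathcal B}}
\def\H{{\mathcal H}}
\def\K{{\mathcal K}}
\def\re{{\rm Re}\,}
\def\im{{\rm Im}\,}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\begin{document}

\title{Classifying the restrictions of positive energy representations of
${\rm Diff}^+(S^1)$ to point stabilizers}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $U^c_h$ be the irreducible positive energy representation of $\diff$
with central charge $c$ and lowest energy $h$, and let $G_n$ be the
stabilizer of $n$ points. When is $U^c_h|_{G_n}$ irreducible, and when are
two such restrictions equivalent? These questions of Weiner are answered
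here for all $c$, $h$ and $n$.

The open case was $c>1$. We prove that then all representations with $h>0$
are equivalent already on $G_1$, and that the vacuum representation joins
them exactly when $n\geq5$. The restriction is irreducible only if $n=1$,
or $h=0$ and $n\leq3$. It follows that the Virasoro net with $c>1$ is not
$4$-regular. We also identify its dual net with the $U(1)$-current net.
\end{abstract}

\section{Introduction}

We study a branching problem for the group $\diff$ of orientation
preserving diffeomorphisms of the circle. The problem comes from chiral
conformal QFT. The irreducible positive energy representations $U^c_h$
describe the sectors of the Virasoro net on $S^1$. Passing to the physical
lightline removes a point of the circle and leaves only the diffeomorphisms
that fix it. If a net is not strongly additive, as is the case for the
Virasoro net with $c>1$ \cite{BSM}, removing points may destroy information.

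With $G_n\subset\diff$ the subgroup fixing $n$ given points, Weiner
\cite{W1} asked for which parameters $U^c_h|_{G_n}$ is irreducible, and for
which ones two restrictions are equivalent. He showed that the restriction
determines $c$, and that for $c\leq1$ it is irreducible and determines $h$.
For $c>1$ he proved irreducibility when $n=1$, and when $h=0$, $n\leq3$. His
main result is the equivalence
$$
U^c_{c/32}|_{G_1}\simeq U^c_{c/32+1/2}|_{G_1}\qquad(c>2),
$$
and he raised the possibility that all positive values of $h$ give the same
restriction. Later, Tanimoto \cite{T1} studied the Lie algebra of $G_1$ and
its Verma modules. Weiner \cite{W2} proved that representations with the
same $c$ are equivalent on the diffeomorphisms supported in a proper
interval. These form a much smaller group, on which $h$ is invisible even
for $c\leq1$. We know of no further progress on the two questions. Here is
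the answer to both.

\begin{theorem}\label{main}
Let $(c,h)$ and $(\tilde c,\tilde h)$ be admissible pairs and $n\geq1$.
\begin{itemize}
\item[(i)] $U^c_h|_{G_n}$ is irreducible if and only if $c\leq1$, or $n=1$,
or $h=0$ and $n\leq3$.
\item[(ii)] $U^c_h|_{G_n}\simeq U^{\tilde c}_{\tilde h}|_{G_n}$ if and only
if $c=\tilde c$ and one of the following holds:
$$
h=\tilde h;\qquad c>1\text{ and }h,\tilde h>0;\qquad c>1\text{ and }n\geq5.
$$
\end{itemize}
\end{theorem}

On the way we show that the vacuum is cyclic for the realization of the
stress-energy field on Fock space due to Buchholz and Schulz-Mirbach
\cite{BSM}. Hence the dual net of the Virasoro net with $c>1$ is the
$U(1)$-current net. In particular it is diffeomorphism covariant, which was
recorded as an open problem in \cite{T2}.

The thresholds in the theorem have a classical explanation, which serves
only as motivation. A stress-energy tensor is a projective structure on the
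circle, and $G_n$ does not see how the $n$ arcs are glued. In the vacuum,
the lost data are the $n-3$ cross-ratios of the points; for $h>0$ there are
two more parameters. After quantization one parameter gives an abelian
commutant, and two give infinite multiplicity. This is the picture suggested
by quantum Teichm\"uller theory, cf.\ \cite{Te}.

The proof has two parts. For $h,\tilde h>0$ there is an obvious candidate
for a vector of lowest energy $\tilde h$ inside $U^c_h|_{G_1}$, and its
squared norm is a conformal block at the boundary of its disc of
convergence. We bound it (Sections 3--5) using two known results: the AGT
formula \cite{AGT}, proved in \cite{AFLT}, and the integral formula of
\cite{FML}. The new ingredient is an inequality for that integral. Its proof
combines a Dyson--Schwinger identity of the kind introduced by Nekrasov
\cite{Nek} with the deformed Virasoro algebra of \cite{SKAO} and the
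reflection operator familiar from Liouville theory \cite{ZZ}. In the second
part (Sections 6 and 7) we attach a current to each point of the circle and
show that it depends H\"older continuously on the point. This lets us glue
currents together, and shift their charge when a third point is removed.

\section{Preliminaries}

We follow the notation of \cite{W1}. Scalar products are antilinear in the
first variable. For a function $g$ on $S^1$ we write $\hat g_n$ for its
Fourier coefficients, $\int g=\hat g_0$ for its mean, and $g'$ for its
derivative with respect to the angle $\theta$. Arcs run anticlockwise.

From now on $c>1$ is fixed and dropped from the notation. For $h\geq0$ let
$V_h$ be the unitary irreducible module with generators $L_n$ and lowest
energy unit vector $\Psi_h$, and let $\H_h$ be its completion. We write
$\Omega=\Psi_0$. The {\bf level} of an eigenvector of $L_0$ is its
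eigenvalue minus $h$. If $h>0$, then $V_h$ is a Verma module \cite{KR}.
For every $h$, a vector of positive level is determined by its images under
the $L_n$, $n>0$; we refer to this as {\bf uniqueness}.

For smooth $f$, the closure $T_h(f)$ of $\sum\hat f_nL_n$ satisfies
$T_h(f)^*=T_h(\bar f)$. For real $f$ we have
$U_h({\rm Exp}(f))=e^{iT_h(f)}$, and these operators preserve the smooth
vectors of $L_0$ \cite{GW}. Let $G_S$ be the group fixing each point of a
finite set $S\neq\emptyset$. The elements ${\rm Exp}(f)$ with $f|_S=0$
generate a dense subgroup of $G_S$. Indeed, linear interpolation on the
universal cover exhibits any element as the flow of a time dependent field
vanishing on $S$, and this field can be approximated by piecewise constant
ones.

Put $K_n=L_0-L_n$. These operators span, with the identity, a Lie algebra
$\mathfrak K$. We use the following results of \cite{W1}: the restrictions
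$U_h|_{G_1}$ and $U_0|_{G_3}$ are irreducible (Cor.\ 3.6, Prop.\ 4.3), and
$V_h$ is the only unitary $\mathfrak K$-module of central charge $c$
generated by a unit vector $\Psi$ with $K_n\Psi=h\Psi$ for $n>0$
(Lemma 3.5 and Section 6).

Let $\A(I)$ be the von Neumann algebra generated by the $e^{iT_0(f)}$ with
$f$ supported in the open interval $I$. This net has the Reeh--Schlieder and
Bisognano--Wichmann properties and satisfies Haag duality \cite{GF}. By
\cite{W2} there are locally normal representations $\pi_h$ with
$\pi_h(e^{iT_0(f)})=e^{iT_h(f)}$.

Let $F$ be the algebraic Fock space of the $U(1)$ current, with
$[J_n,J_m]=n\delta_{n,-m}$, $J_0=0$, and vacuum also denoted by $\Omega$.
Write $L^{\rm S}_n$ and $T^{\rm S}(f)$ for the Sugawara operators, and
$J(g)=\sum\hat g_nJ_n$. The Weyl operators $e^{iJ(g)}$ on $\overline F$
depend strongly continuously on real $g\in H^{1/2}(S^1)$. They generate a
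strongly additive net $\B(I)$ \cite{BSM}, and $e^{iJ(g)}\in\B(I)$ for
Lipschitz $g$ vanishing outside $I$. Its representations are known:

\begin{itemize}
\item[(R)] Suppose that normal representations of the algebras $\B(I)$ on
one separable Hilbert space are given, for $I$ in an open cover of $S^1$.
Suppose that they agree on overlaps and commute on disjoint subintervals.
Then the space has the form $\overline F\otimes\K$, and there is a
self-adjoint $X$ on $\K$ such that $e^{iJ(g)}$ acts as
$e^{iJ(g)}\otimes e^{i\hat g_0X}$.
\end{itemize}
Indeed, such data extend to a representation of the net
\cite[Lemma 1.9]{BDH}, and every representation is a direct integral of the
charged Fock representations of \cite{BMT}; see \cite{MS}.

\section{From a lowest energy vector to an intertwiner}

Let $h,\tilde h>0$. Since $V_h$ is an irreducible Verma module, there are
unique vectors $\Phi_k\in V_h$ of level $k$ with $\Phi_0=\Psi_h$ and
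\begin{equation}\label{Phi}
L_n\Phi_k=(h-\tilde h+k-n)\,\Phi_{k-n}\qquad(1\leq n\leq k).
\end{equation}
They are the components of a primary field of weight $0$ applied to
$\Psi_{\tilde h}$. Thus $\sum\|\Phi_k\|^2z^k$ is the four-point conformal
block with internal weight $h$ and external weights
$(\tilde h,0,0,\tilde h)$.

\begin{proposition}\label{vector}
If $\sum\|\Phi_k\|^2<\infty$, there is a unitary $W:\H_{\tilde h}\to\H_h$
with $WT_{\tilde h}(f)W^*=T_h(f)$ for all real smooth $f$ with $f(1)=0$.
\end{proposition}
\begin{proof}
The operators $K_n$ act on the direct product of the levels of $V_h$. Since
$\overline{K_n}=K_{-n}^*$, the domain of $\overline{K_n}$ consists of all
$v\in\H_h$ with $K_nv\in\H_h$. The identity
$$
\|K_{-n}v\|^2=\|K_nv\|^2+2n\,\re\langle v,K_nv\rangle+
\tfrac c{12}(n^3-n)\|v\|^2\qquad(v\in V_h)
$$
shows that $\overline{K_n}$ and $\overline{K_{-n}}$ have the same domain.

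By (\ref{Phi}), $\Phi=\sum\Phi_k$ satisfies $K_n\Phi=\tilde h\Phi$ for
$n>0$. Let $E_l$ be the span of the vectors $K_{-n_1}\cdots K_{-n_j}\Phi$
with $n_i>0$ and $j\leq l$. The commutation relations give
$K_nE_l\subset E_l$ for $n>0$. Hence $E_l\subset\H_h$ implies
$E_{l+1}\subset\H_h$. So $\bigcup E_l$ is a unitary $\mathfrak K$-module
inside $\H_h$, and it is isomorphic to $V_{\tilde h}$.

The resulting isometry $W$ satisfies $WT_{\tilde h}(f)\subset T_h(f)W$ for
real trigonometric polynomials with $f(1)=0$. It therefore intertwines the
unitaries $e^{itT(f)}$, first for these $f$ and then, by continuity, for all
smooth $f$ with $f(1)=0$. Its range is invariant under $U_h(G_1)$, so $W$ is
onto.
\end{proof}

\section{An inequality for a gas on the circle}

Let $q_1,q_2$ be nonzero points of the open unit disc, either both positive
or complex conjugate. Put
$$
p=q_1q_2,\qquad \mu_n=\frac{(1-q_1^n)(1-q_2^n)}n>0,\qquad
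\nu=\frac{1-p}{\mu_1},
$$
$$
\zeta(x)=\frac{(1-x)(1-px)}{(1-q_1x)(1-q_2x)}=
\exp\Big(-\sum_{n\geq1}\mu_nx^n\Big).
$$
Note that $\zeta(1/px)=\zeta(x)$, that $\zeta(x)\sim\nu(1-x)$ at $x=1$, and
that $\zeta(x)\zeta(1/x)\geq0$ on $S^1$. For $f\in C(S^1)$ define
$$
Z(z;f)=\sum_{k\geq0}\frac{(z\nu)^k}{k!}\int_{(S^1)^k}
\prod_{i\neq j}\zeta(x_i/x_j)\prod_if(x_i)\frac{dx_i}{2\pi ix_i}.
$$
It is known (see the proof of Lemma 1 in \cite{FML}) that
$$
Z(z;1)=\exp\sum_{n\geq1}\frac{1-p^n}{(1-q_1^n)(1-q_2^n)}\frac{z^n}n .
$$
In particular $Z(z;1)$ converges and has no zeros for $|z|<1$.

\begin{proposition}\label{gas}
Let $g(x)=\sum_{n\geq1}(\alpha_nx^n+\beta_nx^{-n})$ be smooth on $S^1$. The
power series $Z(z;e^g)/Z(z;1)$ converges for $|z|<1$, and there
$$
\left|\frac{Z(z;e^g)}{Z(z;1)}\right|\leq
\exp\sum_{n\geq1}\frac{|\alpha_n|^2+|\beta_n|^2}{2\mu_n}.
$$
\end{proposition}
\begin{proof}
Regard the quotient as a formal series $E(\alpha,\beta)$. Its coefficients
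are moments of the power sums $s_n=\sum_ix_i^n$, and they are holomorphic in
$|z|<1$ because $|s_n|\leq k$. Give $\alpha_n$ and $\beta_n$ degree $n$. By
rotation invariance, each term of $E$ has equal degrees in $\alpha$ and in
$\beta$.

{\it Step 1: a functional equation.} The rational function
$\Upsilon(w)=\prod_i\zeta(w/x_i)^{-1}$ has the expansions
$$
\Upsilon_0=\exp\sum\mu_ns_{-n}w^n,\qquad
\Upsilon_\infty=\exp\sum\mu_ns_n(pw)^{-n}
$$
at $0$ and $\infty$. For distinct $x_i$ its poles are simple, at $x_i$ and
$x_i/p$. By the residue theorem the coefficient of $w^m$ in
$\Upsilon_0-\Upsilon_\infty$ is
$$
\frac1\nu\sum_ix_i^{-m}\Big(\prod_{j\neq i}\zeta(x_i/x_j)^{-1}
-p^m\prod_{j\neq i}\zeta(x_j/x_i)^{-1}\Big).
$$
Insert this in the integrals defining $Z(z;e^g)$. In the $i$-th term, half of
the interaction between $x_i$ and the other variables cancels, and the
integral over $x_i$ extracts a Fourier coefficient. With $[w]$ denoting the
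sequence $(\mu_nw^n)_{n\geq1}$, we obtain the identity of formal series
\begin{multline}\label{loop}
E(\alpha,\beta+[w])-E(\alpha+[1/pw],\beta)\\
=z\,e^{g(w)}E(\alpha-[1/w],\beta)-z\,e^{g(pw)}E(\alpha,\beta-[pw]).
\end{multline}

{\it Step 2: an intertwining relation.} Let $\sigma_n=(1+p^n)^{-1}$. Give
$\CC[\alpha_1,\alpha_2,\dots]$ the scalar product with $\|1\|=1$ and
$(\sigma_n\alpha_n)^*=\mu_n\partial_{\alpha_n}$. Its reproducing kernel is
$e_\beta(\alpha)=\exp\sum\sigma_n\alpha_n\beta_n/\mu_n$. Define a series $N$
and a degree preserving operator $\mathcal R=\mathcal R(z)$ by
$$
E=N\exp\sum(1-\sigma_n)\alpha_n\beta_n/\mu_n,\qquad
N(\cdot,\beta)=\mathcal Re_\beta .
$$
Then $\mathcal R1=1$. Let
$$
Y^\alpha_\pm(w)=\exp\Big(\pm\sum\sigma_n\alpha_nw^n\Big)
\exp\Big(\mp\sum\mu_nw^{-n}\partial_{\alpha_n}\Big),
$$
and define $Y^\beta_\pm$ likewise. Divide (\ref{loop}) by $E/N$ and by
$\exp\sum\sigma_n(p^n\alpha_nw^n+\beta_nw^{-n})$. Since
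$1-\sigma_n=p^n\sigma_n$, the result is
$$
\big(Y^\beta_-(1/w)+zY^\beta_+(1/pw)\big)N=
\big(Y^\alpha_-(pw)+zY^\alpha_+(w)\big)N.
$$
We have $Y^\beta_\pm(w)e_\beta=Y^\alpha_\mp(1/w)e_\beta$. Moreover, if
$Y^\alpha_+(p^{-1/2}w)=\sum A_mw^m$, then
$Y^\alpha_-(p^{1/2}w)=\sum A_{-m}^*w^m$. Hence, for every integer $m$,
\begin{equation}\label{qvir}
\mathcal R\,(A_m+zA_{-m}^*)=(zA_m+A_{-m}^*)\,\mathcal R .
\end{equation}
(The operators on the two sides generate deformed Virasoro algebras
\cite{SKAO}.)

{\it Step 3: $\mathcal R$ is a contraction.} The coefficients $g_m$,
$m\geq1$, of $\exp\sum\sigma_n\alpha_np^{-n/2}w^n$ generate the polynomial
algebra. By the definition of $Y^\alpha_+$, every $g_mv$ is a finite sum
$\sum_{l\geq0}A_{m+l}v_l$. By induction on the degree, the vectors
$A_{m_1}\cdots A_{m_j}1$ with $m_i\geq1$ span the polynomial algebra. In a
given degree the same is true with $A_m+zA^*_{-m}$ in place of $A_m$, for
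all but finitely many $z$.

By (\ref{qvir}), $\mathcal R(z)$ is therefore rational in $z$ in each degree,
and (\ref{qvir}) holds identically. For $|z|=1$, the adjoint of (\ref{qvir})
for $-m$, multiplied by $z$, reads
$$
(A_m+zA^*_{-m})\,\mathcal R^*=\mathcal R^*(zA_m+A^*_{-m}).
$$
So $\mathcal R^*\mathcal R$ commutes with $A_m+zA_{-m}^*$ and fixes $1$. In
each degree, $\mathcal R(z)$ is thus unitary at all but finitely many points
of $S^1$. It has no poles in the open disc, so the maximum principle gives
$\|\mathcal R(z)\|\leq1$ for $|z|<1$.

Consequently the sum of the absolute values of the homogeneous parts of $N$
is at most $\|e_{\bar\alpha}\|\|e_\beta\|
=\exp\sum\sigma_n(|\alpha_n|^2+|\beta_n|^2)/2\mu_n$. So $E$ sums to a
holomorphic function on the disc obeying the stated bound. For small $|z|$
all series converge absolutely, and this function is $Z(z;e^g)/Z(z;1)$.
\end{proof}

\section{Equivalence with $\mathbf{h,\tilde h>0}$}

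Write
$$
c=1+6Q^2,\quad Q=b+b^{-1}>0,\quad h=Q^2/4-P^2,\quad
\tilde h=Q^2/4-\tilde P^2 .
$$
Here $b>0$, or $|b|=1$ and $\re b>0$. The numbers $P,\tilde P$ are real or
imaginary, and $h,\tilde h>0$ means $|\re P|,|\re\tilde P|<Q/2$. Thus
$$
D(h,\tilde h)=\int_0^\infty
\frac{4(\cosh Pt-\cosh\tilde Pt)^2}{(e^{bt}-1)(e^{t/b}-1)}\,\frac{dt}t
$$
is finite. It is continuous in $(c,h,\tilde h)$, and it is
$O((h-\tilde h)^2)$ as $\tilde h\to h$.

\begin{proposition}\label{norm}
For $c>1$ and $h,\tilde h>0$ we have
$\sum_k\|\Phi_k\|^2\leq e^{D(h,\tilde h)}$.
\end{proposition}
\begin{proof}
Each $\|\Phi_k\|^2$ is continuous in the parameters. So we may assume that
$b^2$ is not rational and that $2P\notin b\mathbb Z+b^{-1}\mathbb Z$.

Put $(P_1,P_2)=(P,-P)$, and similarly for $\tilde P$. For a pair of Young
diagrams $(Y_1,Y_2)$ and a box $s=(i,j)\in Y_\alpha$, let
$$
\phi_s=P_\alpha+(i-1)b+(j-1)/b,\qquad
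E_{\alpha\beta}(s)=P_\alpha-P_\beta-b\,l_{Y_\beta}(s)+(a_{Y_\alpha}(s)+1)/b,
$$
where $a$ and $l$ are arm and leg lengths. We apply the AGT formula
\cite[Section 1 and Prop.\ 2.1]{AFLT} with the two middle parameters
$\alpha_2=\alpha_3=0$. Its $U(1)$ factor is then $1$, and it says
\begin{equation}\label{agt}
\|\Phi_k\|^2=\sum_{|Y_1|+|Y_2|=k}\ \prod_{\alpha,\beta=1}^2\
\prod_{s\in Y_\alpha}
\frac{(\phi_s-\tilde P_\beta)(\phi_s+Q+\tilde P_\beta)}
{E_{\alpha\beta}(s)\,(Q-E_{\alpha\beta}(s))}.
\end{equation}

For small $\hbar>0$ take $q_1=e^{-\hbar b}$, $q_2=e^{-\hbar/b}$,
$u_\alpha=e^{-\hbar(Q/2+P_\alpha)}$,
$\tilde u_\alpha=e^{-\hbar(Q/2+\tilde P_\alpha)}$, and
$$
f(x)=\prod_{\alpha=1}^2
\frac{(1-\tilde u_\alpha x)(1-\tilde u_\alpha/x)}{(1-u_\alpha x)(1-u_\alpha/x)}.
$$
By \cite[Theorem 1]{FML}, the coefficient of $z^k$ in $Z(z;p^{-1}x^2f)$ is
$$
\sum_{|Y_1|+|Y_2|=k}\ \prod_{\alpha,\beta=1}^2\ \prod_{s\in Y_\alpha}
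\frac{(x_s-\tilde u_\beta)(x_s-\tilde u_\beta^{-1})}
{(1-e^{-\hbar E_{\alpha\beta}(s)})(1-e^{-\hbar(Q-E_{\alpha\beta}(s))})},
\qquad x_s=e^{-\hbar(Q/2+\phi_s)}.
$$
That theorem applies directly for imaginary $P$, where its contour can be
dilated to the unit circle. The identity extends to $|\re P|<Q/2$ by
analytic continuation. Comparing with (\ref{agt}), we see that
$Z(z;x^2f)\to\sum\|\Phi_k\|^2z^k$ coefficientwise as $\hbar\to0$.

We claim that $Z(z;f)/Z(z;1)$ has the same limit. For this we use the Mayer
expansion, which was applied to such integrals in \cite{MY}. Put
$x=e^{i\hbar t}$ with $|t|\leq\pi/\hbar$. Because
$$
(1-e^{-\hbar s}x)(1-e^{-\hbar s}/x)=
4e^{-\hbar s}\big(\sinh^2\tfrac{\hbar s}2+\sin^2\tfrac{\hbar t}2\big),
$$
both $f(x)$ and $\zeta(x)\zeta(1/x)$ are quotients of monic quadratic
polynomials in $4\hbar^{-2}\sin^2(\hbar t/2)$. The coefficients converge as
$\hbar\to0$, and the limiting denominators have no zeros on $[0,\infty)$.
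Hence, uniformly in small $\hbar$,
\begin{equation}\label{decay}
|f(x)-1|+|\zeta(x)\zeta(1/x)-1|\leq C(1+t^2)^{-1}.
\end{equation}
Let $\psi_k$ be the sum, over connected graphs on $\{1,\dots,k\}$, of the
product of $\zeta(x_i/x_j)\zeta(x_j/x_i)-1$ over the edges. The coefficient
of $z^k$ in $\log Z(z;f)-\log Z(z;1)$ is
$$
\frac{(\hbar\nu)^k}{(2\pi)^kk!}\int\psi_k\Big(\prod_if(x_i)-1\Big)\,
dt_1\cdots dt_k .
$$
The coefficient in $\log Z(z;x^2f)$ is the same integral with the extra
factor $\prod x_i^2$, since $\psi_k\prod x_i^2$ integrates to zero by
rotation invariance. Now $\hbar\nu\to Q$ and
$|\prod f(x_i)-1|\leq C_k\sum|f(x_i)-1|$. For the $i$-th term and a given
graph, choose a spanning tree. Use $t_i$ and the differences along its edges,
modulo $2\pi/\hbar$, as variables $\tau_1,\dots,\tau_k$. By (\ref{decay}) the
integrand is dominated by $C_k\prod(1+\tau_j^2)^{-1}$, and $\prod x_i^2\to1$
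pointwise. So the two coefficients are bounded and their difference tends to
zero. This proves the claim.

Finally, $f=e^g$ with
$\alpha_n=\beta_n=\frac2np^{n/2}(\cosh n\hbar P-\cosh n\hbar\tilde P)$.
The exponent in Proposition \ref{gas} is a Riemann sum of mesh $\hbar$ for
$D(h,\tilde h)$. The quotients $Z(z;f)/Z(z;1)$ are thus uniformly bounded in
the disc, and they converge there locally uniformly. Hence
$\sum\|\Phi_k\|^2z^k\leq e^{D(h,\tilde h)}$ for $0<z<1$. Let $z\uparrow1$.
\end{proof}

\begin{corollary}\label{positive}
For $h,\tilde h>0$ we have $U_h|_{G_1}\simeq U_{\tilde h}|_{G_1}$, and
$U_h|_{G_2}$ is reducible.
\end{corollary}
\begin{proof}
The equivalence follows from Propositions \ref{vector} and \ref{norm}. Take
$\tilde h\neq h$, and let $W_1,W_2$ be the intertwiners belonging to two
different points. Then $W_1W_2^*$ commutes with $U_h(G_2)$. Every vector
field is the sum of one vanishing at the first point and one vanishing at
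the second. So if $W_1W_2^*$ were scalar, $W_1$ would intertwine the two
operators $L_0$, which have different spectra.
\end{proof}

\section{Constructing currents in the vacuum representation}

Let $\kappa=\sqrt{(c-1)/12}$. For $\lambda\in\CC$, let $F_\lambda$ be the
space $F$ with the well-known Virasoro action
$$
L^\lambda_n=L^{\rm S}_n+(\lambda+i\kappa n)J_n+
\tfrac12(\lambda^2+\kappa^2)\delta_{n,0}.
$$
It has central charge $c$, and the adjoint of $L^\lambda_n$ is
$L^{\bar\lambda}_{-n}$. Norms on $F_\lambda$ are always Fock norms.

\begin{lemma}\label{refl}
For $\im\lambda\leq0$, $F_\lambda$ is the Verma module generated by $\Omega$.
The homomorphism $R(\lambda):F_\lambda\to F_{-\lambda}$ fixing $\Omega$ is a
contraction, holomorphic in $\lambda$ and unitary for real $\lambda$. The
quotient map $\Pi:F_{-i\kappa}\to V_0$ satisfies
$$
\|\Pi v\|^2=\langle v,R(-i\kappa)v\rangle\leq\|v\|^2 .
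$$
Finally, every vector of level $\geq2$ lies in $\sum_{n>0}L^{i\kappa}_{-n}F$.
\end{lemma}
\begin{proof}
The operator
$$
\sum_{n>0}nJ_{-n}L^{\rm S}_n=\tfrac12\sum_{k,l>0}(k+l)
(J_{-k-l}J_kJ_l+J_{-k}J_{-l}J_{k+l})
$$
is symmetric. Let $v$ have level $k\geq1$ and be orthogonal to
$\sum_{n>0}L^\lambda_{-n}F$. Then $L_n^{\bar\lambda}v=0$ for $n>0$, so
$$
0=\im\sum_{n>0}n\langle J_nv,L^{\bar\lambda}_nv\rangle
=\sum_{n>0}n(\kappa n-\im\lambda)\|J_nv\|^2 .
$$
For $\im\lambda\leq0$ this gives $v=0$. Thus $\Omega$ generates $F_\lambda$,
and counting dimensions shows that $F_\lambda$ is a Verma module. For
$\lambda=i\kappa$ it gives $v\in\CC J_{-1}^k\Omega$. Then
$0=L_2^{-i\kappa}v=\frac12J_1^2v$ forces $v=0$ if $k\geq2$.

On each level $R(\lambda)$ is rational, without poles in $\im\lambda\leq0$.
For real $\lambda$ both modules are unitary, so $R(\lambda)$ is unitary. The
maximum principle gives $\|R(\lambda)\|\leq1$. Lastly,
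$\langle v,R(-i\kappa)w\rangle$ is a normalized contravariant form on
$F_{-i\kappa}$, so it equals $\langle\Pi v,\Pi w\rangle$.
\end{proof}

\begin{lemma}\label{lines}
There are vectors $\chi_k\in V_0$ of level $k$ with $\chi_0=\Omega$ and
$L_n\chi_k=(k-1)\chi_{k-n}$ for $1\leq n\leq k$. For some
$\epsilon\in(0,1)$,
$$
\Big\|\sum r^k\chi_k\Big\|\leq(1-r^2)^{\epsilon-1}\qquad(0\leq r<1).
$$
\end{lemma}
\begin{proof}
For $\sigma\in\CC$ consider the coherent vector
$$
C(\sigma)=\exp\Big(-i\sigma\sum_{n>0}\frac{r^n}nJ_{-n}\Big)\Omega
=\sum r^kC_k ,
$$
whose norm is $(1-r^2)^{-|\sigma|^2/2}$. From $J_nC_k=-i\sigma C_{k-n}$ we get
$$
L^{-i\kappa}_nC_k=\big(k-n+(n-1)\Delta\big)C_{k-n},\qquad
\Delta=\kappa\sigma-\sigma^2/2 .
$$
By uniqueness, $\Pi C_k$ depends only on $\Delta$. So the entire function
$G(\sigma)=(1-r^2)^\Delta\,\Pi C(\sigma)$ satisfies
$G(2\kappa-\sigma)=G(\sigma)$. By Lemma \ref{refl},
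$$
\|G(\sigma)\|\leq(1-r^2)^{x(\kappa-x)},\qquad x=\re\sigma .
$$
Fix a small $x_0\in(0,\kappa)$ and put $\epsilon=x_0(\kappa-x_0)$. The bound
$(1-r^2)^\epsilon$ holds on the line $x=x_0$, hence on $x=2\kappa-x_0$. By
the three lines theorem it holds in between. For small $x_0$ this strip
contains $\sigma=\kappa+\sqrt{\kappa^2-2}$, where $\Delta=1$. Take
$\chi_k=\Pi C_k$ at that point.
\end{proof}

We now recall the construction of \cite{BSM}, in the form given in
\cite[Prop.\ 5.1]{W1}. For smooth $f$ with $f(1)=0$ put
\begin{equation}\label{bsm}
\tilde T(f)=T^{\rm S}(f)+\kappa J\big(f'-f\cot\tfrac\theta2\big).
\end{equation}
For real $f$ this is essentially self-adjoint on $F$. It defines a unitary
representation of $\mathfrak K$ of central charge $c$, in which for $n>0$
\begin{equation}\label{bsmmodes}
-K_n=L^{\rm S}_n-L^{\rm S}_0+i\kappa J(c_n(1,\cdot)),\quad
c_n(x,y)=(n+1)(x^n+y^n)-2\frac{x^{n+1}-y^{n+1}}{x-y}.
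\end{equation}
Since $K_n\Omega=0$ for $n>0$, we may identify $V_0$ with the
$\mathfrak K$-module generated by $\Omega\in F$. The subspace
$\H_0\subset\overline F$ then reduces $\tilde T(f)$, and the restriction is
$T_0(f)$. Let $e$ be the projection onto $\H_0$. For $|y|<1=|a|$ put
$$
J(y)\Omega=\sum_{n\geq1}y^{n-1}J_{-n}\Omega,\qquad
j(a,y)=a^{L_0-1}\,e\,J(y/a)\Omega .
$$

\begin{lemma}\label{bilocal}
The level $k$ component $j_k(x,y)$ is a homogeneous polynomial of degree
$k-1$, and $\Lambda_k(x,y)=\int_x^yj_k(x,t)\,dt$ is symmetric in $x,y$. The
function $j$ extends continuously to $|x|\leq1$, $|y|<1$, holomorphically
for $|x|<1$. With $\vartheta=\|eJ_{-1}\Omega\|\leq1$ and $B=\partial_xj$,
\begin{equation}\label{bounds}
\|j(x,y)\|\leq\frac\vartheta{1-|y|^2},\qquad
\|B(x,y)\|\leq C\,\frac{\big((1-|x|^2)(1-|y|^2)\big)^{\epsilon-1}}
{|1-\bar xy|^{2\epsilon}} .
\end{equation}
\end{lemma}
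\begin{proof}
Extend $j_k$ by homogeneity to $|y|<|x|$. Apply (\ref{bsmmodes}) to
$J(y)\Omega$, project by $e$, and use
$L_0j-\partial_y(yj)=x\partial_xj$. This gives, level by level,
\begin{equation}\label{ward}
L_nj=x^{n+1}\partial_xj+\partial_y(y^{n+1}j)+
i\kappa\,\partial_yc_n(x,y)\,\Omega\qquad(n>0),
\end{equation}
first at $x=1$ and then for all $x$ by homogeneity. As $j_0=0$, uniqueness
and induction show that $j_k$ is a polynomial. Since $c_n(x,x)=0$,
integration gives, for the formal sum $\Lambda=\sum\Lambda_k$,
$$
L_n\Lambda=(x^{n+1}\partial_x+y^{n+1}\partial_y)\Lambda+i\kappa c_n\Omega .
$$
This recursion is symmetric in $x,y$, so $\Lambda$ is symmetric.

Let $\gamma$ be a M\"obius transformation. We claim that
\begin{equation}\label{cov}
U_0(\gamma)j(a,y)=\partial\gamma(y)\,j(\gamma a,\gamma y),
\end{equation}
where $\partial\gamma$ is the complex derivative. For rotations this holds by
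definition. For $\gamma(1)=1=a$ it is the covariance of the current, because
$c_1=0$ and so $K_{\pm1}$ are the Sugawara generators. The general case is a
composition of these. Choosing $\gamma$ with $\gamma y=0$ gives the first
bound for $|x|=1$. Since the $j_k$ are polynomials, the Poisson integral in
$x$ gives the required extension. The first bound and (\ref{cov}) persist
for $|x|<1$.

Differentiate (\ref{ward}) in $x$ and set $y=0$. By uniqueness,
$B(x,0)=-2i\kappa\sum_{k\geq2}x^{k-2}\chi_k$. So
$\|B(x,0)\|\leq C(1-|x|^2)^{\epsilon-1}$ by Lemma \ref{lines}. If
$\gamma y=0$, then
$\|B(x,y)\|=|\partial\gamma(x)\,\partial\gamma(y)|\,\|B(\gamma x,0)\|$. The
second bound follows from
$|\partial\gamma(x)|=(1-|\gamma x|^2)/(1-|x|^2)$ and
$1-|\gamma x|^2=(1-|x|^2)(1-|y|^2)/|1-\bar xy|^2$.
\end{proof}

\begin{proposition}\label{cyclic}
$\H_0=\overline F$.
\end{proposition}
\begin{proof}
Let $r_k(\lambda)=\langle J_{-k}\Omega,R(\lambda)J_{-k}\Omega\rangle/k$, and
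$$
\varrho_t(\lambda)=\Big(\sum_{k\geq1}r_k(\lambda)\frac{t^k}k\Big)\Big/
\log\frac1{1-t}\qquad(0<t<1).
$$
This is holomorphic and bounded by $1$ in the lower half-plane.

Let $\lambda\neq0$ be real and identify $F_\lambda$ with $V_h$,
$h=(\lambda^2+\kappa^2)/2$. The vectors
$\xi_k=-\partial_{\tilde h}\Phi_k|_{\tilde h=h}$ satisfy
$L_n\xi_k=(k-n)\xi_{k-n}+\delta_{n,k}\Omega$. By Proposition \ref{norm},
$\sum\|\xi_k\|^2<\infty$. Uniqueness gives
$J_{-k}\Omega-R(\lambda)^{-1}J_{-k}\Omega=2\lambda k\,\xi_k$. Taking norms,
$$
\sum_k\frac{1-\re r_k(\lambda)}k=2\lambda^2\sum_k\|\xi_k\|^2<\infty .
$$
So $\re\varrho_t(\lambda)\to1$ as $t\uparrow1$. By the Poisson formula,
$\varrho_t(-i\kappa)\to1$.

On the other hand, (\ref{ward}) at $x=0$ and uniqueness give
$j(0,y)=\sum y^{k-1}\Pi J_{-k}\Omega$. By Lemma \ref{refl} and
(\ref{bounds}), $\sum kr_k(-i\kappa)t^{k-1}\leq\vartheta^2(1-t)^{-2}$.
Integrating, dividing by $t$ and integrating again, we get
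$\varrho_t(-i\kappa)\leq\vartheta^2$. Therefore $\vartheta=1$, that is,
$J_{-1}\Omega\in\H_0$.

The space $F\cap\H_0$ is $\mathfrak K$-invariant and contains the Fock levels
$0$ and $1$. By the adjoint of (\ref{bsmmodes}), $-K_{-n}$ equals
$L^{i\kappa}_{-n}$ plus terms that raise the Fock level by less than $n$. The
last statement of Lemma \ref{refl} and induction show that $F\subset\H_0$.
\end{proof}

Thus $\H_0$ carries a current attached to the point $1$. Rotating it, we get
for each $a\in S^1$ a current and a net
$$
J^a(g)=a^{L_0}J(g(a\,\cdot))a^{-L_0},\qquad
\B^a(I)=a^{L_0}\B(a^{-1}I)a^{-L_0}.
$$
For $g\in H^{1/2}$,
\begin{equation}\label{Ja}
J^a(g)\Omega=\lim_{r\uparrow1}\oint g(y)\,r\,j(a,ry)\,\frac{dy}{2\pi i}.
\end{equation}

\begin{corollary}\label{nets}
\begin{itemize}
\item[(i)] If $a\notin I$, then $\A(I)\subset\B^a(I)$, with equality if $a$ is
an endpoint of $I$.
\item[(ii)] Let $S$ be finite, $|S|\geq2$. A bounded operator that
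intertwines $\pi_h$ and $\pi_{\tilde h}$ on the algebras of the arcs of
$S^1\setminus S$ also intertwines $U_h|_{G_S}$ and $U_{\tilde h}|_{G_S}$. In
particular, these algebras generate $U_h(G_S)''$.
\end{itemize}
\end{corollary}
\begin{proof}
By (\ref{bsm}) and the Trotter formula, $e^{iT_0(f)}\in\B^a(I)$ whenever $f$
is supported in $I$ and $f(a)=0$. This gives the inclusion in (i). If $a$ is
an endpoint of $I$, the dilations of $I$ fix $a$, so they are implemented by
the same unitaries for the two nets. Hence $\A(I)$ is invariant under the
modular group of $(\B^a(I),\Omega)$. As $\Omega$ is cyclic for $\A(I)$,
equality follows from Takesaki's theorem \cite{Tak}.

If $a$ cuts $I$ into $I_\pm$, then $\B^a(I)=\A(I_-)\vee\A(I_+)$ by (i) and
strong additivity. A field vanishing on $S$ is a finite sum of such fields,
each supported in an interval containing at most one point of $S$. So (ii)
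follows from local normality and the Trotter formula.
\end{proof}

\section{Three, four and five points}

For a real smooth $\varphi$ with $\int\varphi=1$, the substitution
$J^a(g)\mapsto J^a(g)+t\int\varphi g$ defines normal automorphisms $\rho_t$
of the algebras $\B^a(I)$. They shift the charge by $t$. We first show that
this charge cannot be detected on three arcs.

\begin{proposition}\label{three}
Let $I_1=(a_1,a_2)$, $I_2=(a_2,a_3)$, $I_3=(a_3,a_1)$ be the arcs determined
by three points, and let $\varphi$ be supported in $I_1$. For each $t\in\RR$
there is a unitary $u_t\in\A((a_1,a_3))$ that commutes with $\A(I_2)$ and
implements $\rho_t$ on $\A(I_1)=\B^{a_1}(I_1)$.
\end{proposition}
\begin{proof}
By (\ref{bounds}) and homogeneity, $\|\Lambda_k(x,y)\|\leq Ck$ for
$|x|,|y|\leq1$. Consider the formal vector
$$
\xi=i\int\varphi\,\Lambda(a_1,\cdot)-\frac i2\big(\Lambda(a_1,a_2)+
\Lambda(a_1,a_3)-\Lambda(a_2,a_3)\big).
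$$
We claim that $\xi\in\H_0$. Write
$$
\Lambda(x,y)=\Lambda(x,0)+\Lambda(0,y)+\int_0^x\!\!\int_0^yB .
$$
By (\ref{bounds}), the double integral along radii converges in norm,
uniformly for $x,y\in S^1$ at a positive distance. By symmetry the terms
$\Lambda(a_l,0)$ cancel in $\xi$. What remains is
$\int\varphi\,\Lambda(0,\cdot)$, which converges because $\varphi$ is smooth.

Let $\mathcal G_l$ be the group generated by the $e^{iT_0(f)}$ with $f$
supported in $I_l$. Let $\mathfrak A$ be the $*$-algebra spanned by products
$xy$ with $x\in\A(I_1)$, $y\in\mathcal G_2\mathcal G_3$. It is irreducible,
by Corollary \ref{nets} and the irreducibility of $U_0|_{G_3}$. Given
finitely many such $y$, choose a real $g$ with $g'=\varphi-\varphi_0$, where
$\varphi_0$ is supported in $I_3$, between the supports of the $y$'s and
$a_1$. Then ${\rm Ad}\,e^{itJ^{a_1}(g)}$ acts as $\rho_t$ on $\A(I_1)$ and
fixes the $y$'s. Thus $xy\mapsto\rho_t(x)y$ defines a one-parameter group of
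isometric automorphisms of $\mathfrak A$, again denoted by $\rho_t$. For the
vacuum state $\omega$,
$$
\frac d{dt}\omega(\rho_t(xy))\Big|_{t=0}=i\{J^{a_1}(g)\Omega,xy\},\qquad
\{v,A\}:=\langle v,A\Omega\rangle-\langle A^*\Omega,v\rangle .
$$

We show that $\{J^{a_1}(g)\Omega,xy\}=\{\xi,xy\}$. Both sides are weakly
continuous in $x$, so we may assume $x\in\mathcal G_1$. Put $u=xy$. Then
$u\Omega$ and $u^*\Omega$ are smooth vectors, so
$\Xi(a,a')=\{i\Lambda(a,a'),u\}$ is a continuous function on
$S^1\times S^1$. It vanishes on the diagonal. By (\ref{Ja}),
$$
\{J^a(g_1)\Omega,u\}=\int g_1'\,\Xi(a,\cdot)
$$
for real smooth $g_1$. The operator $u$ is localized in three compact
intervals, one inside each $I_l$. We may choose them so that their complement
$O$ contains the support of $\varphi_0$. If $a\in O$ and $g_1'$ is supported
in $O$, then $J^a(g_1)$ commutes with $u$ by Corollary \ref{nets}(i). Hence
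$\Xi(a,\cdot)$ is constant on $O$, and $\Xi=0$ on $O\times O$. As
$a_1,a_2,a_3\in O$, both sides of the asserted identity equal
$\int\varphi\,\Xi(a_1,\cdot)$.

By the group property, it follows that
$\|\omega\circ\rho_t-\omega\|\leq2|t|\,\|\xi\|$ on $\mathfrak A$. Pure states
at distance less than $2$ give equivalent representations. So $\rho_t$ is
unitarily implemented for small $t$, and hence for all $t$. The implementing
unitary commutes with $\A(I_2)$ and $\A(I_3)$. By Haag duality it lies in
$\A((a_1,a_3))$.
\end{proof}

Next we glue two currents together. Let $\mathcal S$ be the space of real
smooth $g$ with $g(\pm1)=0$. Let $g_+$ and $g_-$ be the parts of $g$ on the
upper and lower half circle. Put
$$
w(g)=e^{iJ^i(g_+)}e^{iJ^{-i}(g_-)}\qquad(g\in\mathcal S).
$$
By Corollary \ref{nets}(i) the two factors are localized in complementary
half circles, so they commute. Hence the $w(g)$ satisfy the same Weyl
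relations as the $e^{iJ(g)}$. Let $Q_1,\dots,Q_4$ be the quarter circles,
starting with $Q_1=(1,i)$ and $Q_2=(i,-1)$. The map $e^{iJ(g)}\mapsto w(g)$
gives isomorphisms $\B(Q_l)\to\A(Q_l)$.

\begin{proposition}\label{four}
There is a factorization $\H_0\cong\overline F\otimes\K_0$ and a self-adjoint
$X_0$ on $\K_0$ such that $w(g)=e^{iJ(g)}\otimes e^{i\hat g_0X_0}$ for all
$g\in\mathcal S$.
\end{proposition}
\begin{proof}
Let $\check J(g)$ be the generator of $t\mapsto w(tg)$, extended complex
linearly. Let $\mathcal P$ be the space of polynomials
$f(y)=\sum_{n\geq1}f_ny^n$ with $f(\pm1)=0$. It is dense for the norm
$(\sum n|f_n|^2)^{1/2}$, since no nonzero combination of the evaluations at
$\pm1$ is bounded. The $\check J(f)$, $f\in\mathcal P$, are the annihilation
operators of a regular representation of the commutation relations over
$\mathcal P$. In (\ref{Ja}), deform both half circles to the diameter. The
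passage to the limit is justified by (\ref{bounds}) and $f(\pm1)=0$, and gives
$$
\check J(f)\Omega=\sum_nf_n\eta_n,\qquad
\eta_n=\int_{-1}^1y^n\big(j(-i,y)-j(i,y)\big)\frac{dy}{2\pi i}.
$$
Integrating $B(\cdot,y)$ from $-i$ to $i$ and using (\ref{bounds}), we get
$\|j(i,y)-j(-i,y)\|\leq C(1-y^2)^{\epsilon-1}$ for real $y$. So
$\|\eta_n\|=O(n^{-\epsilon})$. For an orthonormal basis $f^{(m)}$ chosen in
$\mathcal P$, therefore,
$$
\sum_m\|\check J(f^{(m)})\Omega\|^2=\sum_n\frac{\|\eta_n\|^2}n<\infty .
$$
Conjugation by $w(g)$ changes $\check J(f)$ by a bounded linear functional of
$f$. So the expected particle number is also finite on the vectors
$w(g)\Omega$, which are total by the Reeh--Schlieder property. A regular
representation with a densely defined number form is a multiple of the Fock
representation (\cite{Cha}, \cite[Theorem 5.2.14]{BR}). Thus
$\H_0\cong\overline F\otimes\K_0$, with $w(g)=e^{iJ(g)}\otimes1$ for
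$g\in\re\mathcal P$.

For any $g\in\mathcal S$, the Weyl relations now give
$w(g)=e^{iJ(g)}\otimes v(g)$. Here $v$ is a unitary representation of the
additive group $\mathcal S$, trivial on $\re\mathcal P$ and strongly
continuous for the norm $\|g_+\|_{H^{1/2}}+\|g_-\|_{H^{1/2}}$. It remains to
show that $\re\mathcal P$ is dense in $\{g\in\mathcal S:\hat g_0=0\}$ for
this norm.

The $C^\infty$ closure of $\re\mathcal P$ in $\mathcal S$ is defined by
$\hat g_0=\tilde g(1)=\tilde g(-1)=0$, where $\tilde g$ is the conjugate
function. So a continuous functional vanishing on $\re\mathcal P$ is a
combination of these three. Take a nonzero bump $g\geq0$ supported in
$1<\theta<2$. The functions $g(n\theta)$, supported in $1/n<\theta<2/n$, tend
weakly to zero. On them $\hat g_0$ and $\tilde g(-1)$ tend to zero, while
$\tilde g(1)$ has a nonzero limit. Hence $\tilde g(1)$ does not occur in the
combination. The same holds for $\tilde g(-1)$, and the Hahn--Banach theorem
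finishes the proof.
\end{proof}

\begin{proposition}\label{five}
For every $h\geq0$ the representation $U_h|_{G_4}$ is reducible. The
representations $U_h|_{G_5}$, $h\geq0$, are all equivalent.
\end{proposition}
\begin{proof}
The formula $\varpi(e^{iJ(g)})=e^{iJ(g)}\otimes e^{i\hat g_0X_0}$ defines a
locally normal representation of the net $\B$ on $\H_0$. It maps $\B(Q_l)$
onto $\A(Q_l)$. By strong additivity it maps $\B(I)$ into $\A(I)$ whenever
$I$ is made of two or three consecutive quarter circles. So $\pi_h\circ\varpi$
is defined on such intervals, and (R) applies to the four half circles. We
obtain $\H_h\cong\overline F\otimes\K_h$ and a self-adjoint $X_h$ with
\begin{equation}\label{decomp}
\pi_h\varpi(e^{iJ(g)})=e^{iJ(g)}\otimes e^{i\hat g_0X_h}.
\end{equation}

Choose $a\in Q_2$ and $\varphi$ supported in the arc $(i,a)$. On $\B(Q_2)$ the
map $\varpi$ replaces $J$ by $J^i$, so it carries the automorphism $\rho_t$ of
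$\B(Q_2)$ to the automorphism $\rho_t$ of $\B^i(Q_2)=\A(Q_2)$.

First apply Proposition \ref{three} to the points $i,-1,-i$. The unitary
$\pi_h(u_t)$ implements $\rho_t$ on $\pi_h(\A(Q_2))$ and commutes with the
other three algebras $\pi_h(\A(Q_l))$. By strong additivity it multiplies the
right side of (\ref{decomp}) by $e^{it\int\varphi g}$, for $g$ supported in
any of the half circles, and hence for all $g$. Taking $g$ constant shows that
$1\otimes X_h$ is unitarily equivalent to $1\otimes X_h+t$ for every $t$. So
$X_h$ has spectrum $\RR$, and $\dim\K_h=\infty$. The spectral projections of
$1\otimes X_h$ commute with all four algebras. By Corollary \ref{nets}(ii),
$U_h|_{G_4}$ is reducible.

Let $\tau_t$ be the representation of the four algebras $\A(Q_l)$ on
$\overline F$ given by
$\varpi(e^{iJ(g)})\mapsto e^{it\hat g_0}e^{iJ(g)}$. By (\ref{decomp}), $\pi_h$
is the direct integral of the $\tau_t$ over the spectral decomposition of
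$X_h$. Since $1-\varphi$ is a derivative, a Weyl operator gives
$\tau_t\simeq\tau_0\circ\rho_t$.

Now apply Proposition \ref{three} to the points $i,a,-1$. It gives
$u_t\in\A(Q_2)$ with ${\rm Ad}\,u_t=\rho_t$ on $\A((i,a))$ and on
$\A((a,-1))$; on the latter algebra both are trivial. Conjugation by
$\tau_0(u_t)$ shows that $\tau_t\simeq\tau_0$ on the algebras of the five
arcs determined by $\pm1,\pm i,a$. A direct integral of representations that
are all equivalent to a given one is a multiple of it
\cite[8.1.7]{Dix}; we apply this to countable sets of generators. On the five
arcs, $\pi_h$ is therefore $\tau_0$ with multiplicity $\dim\K_h=\infty$,
whatever $h$ is. Corollary \ref{nets}(ii) gives the assertion.
\end{proof}

It remains to separate the vacuum from the other representations on $G_4$.
The first half of the next proof is Gelfand's involution trick.

\begin{proposition}\label{abelian}
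The commutant of $U_h(G_4)$ is abelian if and only if $h=0$.
\end{proposition}
\begin{proof}
Let $h=0$. Choose $S=\{a_1,a_2,a_3,a_4\}$ with $\bar a_l=a_{5-l}$. For
$x\in U_0(G_S)'$ put
$$
\hat x(\gamma)=\langle\Omega,U_0(\gamma)xU_0(\gamma)^*\Omega\rangle
\qquad(\gamma\in\diff).
$$
This function determines $x$. Indeed, suppose that $\hat x=0$.
Differentiating along products of exponentials shows that the form
$\langle v,xv'\rangle$ vanishes on the submodule of
$\overline{V_0}\otimes V_0$ generated by $\overline\Omega\otimes\Omega$, the
bar denoting the conjugate module. A tensor product of a highest and a lowest
weight module is generated by the product of their extremal vectors, so $x=0$.

The value $\hat x(\gamma)$ is unchanged if $\gamma$ is multiplied by a
M\"obius transformation on the left or by an element of $G_S$ on the right.
Hence it depends only on the cross-ratio of $\gamma(a_1),\dots,\gamma(a_4)$.
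Let $\Theta$ be the antiunitary involution that fixes $\Omega$ and commutes
with all $L_n$. Then $\Theta U_0(\gamma)\Theta=U_0(\iota\gamma\iota)$, where
$\iota(z)=\bar z$. So $x\mapsto x^t=\Theta x^*\Theta$ is an antiautomorphism
of $U_0(G_S)'$, and $\widehat{x^t}(\gamma)=\hat x(\iota\gamma\iota)$. The
points $\iota\gamma\iota(a_l)=\overline{\gamma(a_{5-l})}$ have the same
cross-ratio as the $\gamma(a_l)$. Thus $x^t=x$, and the commutant is abelian.

Now let $h>0$ and suppose that the commutant is abelian. Any two pairs of
points lie in a set of four points. So the commutants $U_h(G_S)'$ with $|S|=2$
generate an abelian algebra $\mathcal N$, normalized by $U_h(\diff)$. For
self-adjoint $x\in\mathcal N$ put $x_t=e^{itL_0}xe^{-itL_0}$. The function
$\langle\Psi_h,xx_t\Psi_h\rangle=\langle\Psi_h,x_tx\Psi_h\rangle$ has only
nonnegative frequencies by its first form, and only nonpositive ones by its
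second. It is therefore constant, which means $x\Psi_h\in\CC\Psi_h$.

Hence every $U_h(\gamma)\Psi_h$ is an eigenvector of $x$. The eigenvalue is
locally constant in $\gamma$, because nearby vectors are not orthogonal. As
$\diff$ is connected and $U_h$ is irreducible, $x$ is scalar. This
contradicts the reducibility of $U_h|_{G_2}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By \cite[Cor.\ 3.3 and Prop.\ 4.2]{W1} we may assume that $c=\tilde c>1$.
(The correction to \cite[Prop.\ 3.2]{W1} made in \cite{T1} does not affect
these results.) Recall that $G_n\subset G_m$ for $n\geq m$, for suitable
choices of the points.

The irreducibility statements in (i) are those of \cite{W1}. Reducibility in
all other cases follows from Corollary \ref{positive} and Proposition
\ref{five}. The same two results give the equivalences in (ii). Finally, for
$h>0$ and $n\leq4$, an equivalence $U_0|_{G_n}\simeq U_h|_{G_n}$ would
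restrict to $G_4$, contradicting Proposition \ref{abelian}.
\end{proof}

We close with the consequences for the net. Recall from \cite{GLW} that a net
is {\bf $n$-regular} if the algebras of the arcs left after removing $n$
points generate all bounded operators. The {\bf dual net} assigns to a bounded
interval of the line $S^1\setminus\{1\}$ the commutant of the algebras of the
two complementary half-lines.

\begin{corollary}
Let $c>1$. The Virasoro net is $3$-regular but not $4$-regular, and its dual
net is the $U(1)$-current net. On the line, all sectors with $h>0$ restrict to
the same irreducible representation, which is not equivalent to the vacuum
one.
\end{corollary}
\begin{proof}
The first and last statements follow from Theorem \ref{main} and Corollary
\ref{nets}(ii). By Corollary \ref{nets}(i), $\A$ and $\B$ agree on
half-lines. By strong additivity and Haag duality for $\B$, the dual net of
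$\A$ is $\B$.
\end{proof}

\end{document}
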